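\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\si}{\Sigma}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\title[A four-piece property for soap films]{A four-piece property for stable soap films and the Bernstein problem for minimal sets in $\mathbb{R}^3$}
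\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every two-dimensional Almgren minimal set in $\R^3$ is a plane, a union of three half-planes or a tetrahedral cone. We also show that a stable integral $2$-varifold in $\R^N$ which is asymptotic to a tetrahedral cone is itself such a cone, and that in $\R^3$ the tetrahedral cone is not a limit of stable integral varifolds without tetrahedral points. The first result answers a question of David.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Ros \cite{R1} says that a great sphere cuts a closed embedded minimal surface of $\mathbb S^3$ into two connected pieces. Lima and Menezes \cite{LM1,LM2} obtained the same conclusion for free boundary minimal hypersurfaces of the ball. In these works the pieces are counted by using Euclidean coordinates as test functions in a stability inequality.

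Here we consider a similar counting problem for soap films. A closed set $E\subset\R^N$ of locally finite $\cH^2$ measure is an {\it Almgren minimal set} if
$$\cH^2(E\cap W)\leq \cH^2\bigl(\varphi(E\cap W)\bigr)$$
for every Lipschitz map $\varphi:\R^N\to\R^N$ such that $W=\{x;\ \varphi(x)\neq x\}$ is bounded. We always take $E$ nonempty and {\it reduced}, that is, equal to the support of $\cH^2|_E$. By the work of Taylor \cite{T}, there are three minimal cones in $\R^3$ up to isometry: the plane $\PP$, the union $\YY$ of three half-planes meeting at $120^\circ$, and the cone $\TT$ over the edges of a regular tetrahedron centered at the origin. We call any isometric copy of one of them in $\R^N$ a cone of {\it type} $\PP$, $\YY$ or $\TT$. David \cite{D} asked whether these cones are the only Almgren minimal sets in $\R^3$. We show that they are.

\begin{thmA}
Every two-dimensional Almgren minimal set in $\R^3$ is a cone of type $\PP$, $\YY$ or $\TT$.
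\end{thmA}

We deduce this from a statement which requires only stability (see Definition \ref{def-stable}), and whose main case holds in any codimension. Cones are taken with multiplicity one.

\begin{thmB}
Let $V$ be a nonzero stable integral $2$-varifold in $\R^N$.
\begin{enumerate}[(i)]
\item If some tangent cone of $V$ at infinity is of type $\TT$, then $V$ is a cone of type $\TT$.
\item If $N=3$ and the density of $V$ at infinity is less than $2$, then $V$ is a cone of type $\PP$, $\YY$ or $\TT$.
\end{enumerate}
\end{thmB}

A pair of parallel planes shows that the constant $2$ is sharp. Part (i) applies to Almgren minimal sets, so it settles the problem studied by Liang \cite{Lia} of whether a minimal set in $\R^N$ that looks like $\TT$ at infinity is a cone. It also has the following local consequence.

\begin{thmC}
Let $V_k$ be stable integral $2$-varifolds in the unit ball of $\R^3$ which converge to $\TT$. Then for large $k$ there are points $p_k\to0$ at which $V_k$ has a tangent cone of type $\TT$.
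\end{thmC}

The main step is a {\it four-piece property}: a stable soap film asymptotic to $\TT$ separates from each other the four regions that it bounds near infinity (Theorem \ref{thm-four}). Our strategy resembles that of \cite{LM2} in outline. If the number of pieces is wrong, a minimization problem with free boundary produces an object whose coordinates are admissible test functions. The interior equation and the boundary condition then leave the cut-off term as the only positive term of the index form; compare Lemma \ref{lem-test} with \cite[Lemma 1]{LM2}. In our setting the surface is already stable, and the minimizing object is a harmonic one-form on it. Testing stability with the coordinates of a harmonic one-form is an idea from another paper of Ros \cite{R2}, which deals with smooth surfaces. We show that it survives at triple junctions. We then pair the resulting Jacobi fields with the infinitesimal rotations, and this pairing computes the periods of the form at infinity.

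Regarding earlier work, David \cite{D} proved Theorem A when the tangent cones at infinity are of type $\PP$ or $\YY$. He also proved it for Mumford--Shah minimal sets, which minimize among a larger class of competitors. There the separation comes from the definition of the competitors, and we follow \cite{D} in deducing the existence of a tetrahedral point from separation. Liang \cite{Lia} excluded the simplest topological type for a counterexample to Theorem A, and left more complicated ones open. G.~Wang \cite{W} proved that stable soap films with quadratic area growth are flat under an orientability hypothesis; no such hypothesis is available for a minimal set. Colombo, Edelen and Spolaor \cite{CES} proved an $\epsilon$-regularity theorem near $\TT$ for stationary varifolds that have a point of high density near the vertex, and they verified this condition for varifolds with a cycle structure. Theorem C verifies it for all stable integral $2$-varifolds in $\R^3$.

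For other developments of the two-piece property we mention the half-space Frankel theorems of Naff and Zhu \cite{NZ}, and its use by Parise and Zhu \cite{PZ} in proving the uniqueness of the critical catenoid.

\section{Preliminary}

\subsection{Stationary varifolds with density less than two}

We refer to \cite{S1} for the basic theory of varifolds. We write $B_r(p)$ for open balls, $B_r=B_r(0)$, and $\cA(a,b)=\{a\leq|x|\leq b\}$. If $V$ is a stationary integral $2$-varifold, then
$$\theta_V(p,r)=\frac{\|V\|(\overline{B_r(p)})}{\pi r^2}$$
is nondecreasing in $r$. Its limit as $r\to0$ is the density $\theta_V(p)$. If $V$ is defined in all of $\R^N$, the limit $\theta_V(\infty)$ as $r\to\infty$ does not depend on $p$, and
\begin{equation}\label{eq-cone}
\theta_V(p)=\theta_V(\infty)\quad\Longrightarrow\quad V\ \text{is a cone with vertex } p.
\end{equation}

Let $v_1,\dots,v_4$ be the unit vectors on the singular rays of $\TT$, so that $\sum v_i=0$. The link of $\TT$ consists of six arcs of length $\ell=\arccos(-1/3)$. The densities of $\PP$, $\YY$ and $\TT$ at the origin are $1$, $3/2$ and $\theta_\TT=3\ell/\pi\approx1.82$.

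\begin{definition}\label{def-stable}
An integral $2$-varifold $V$ in an open set $U\subset\R^N$ is {\it stable} if it is stationary and, for every $\xi\in C_c^\infty(U;\R^N)$, the second derivative at $t=0$ of its mass under the maps $x\mapsto x+t\xi(x)$ is nonnegative. By \cite[\S 9]{S1}, this means that
\begin{equation}\label{eq-second}
\int\Bigl(\sum_i|(D_{e_i}\xi)^\perp|^2+(\diver_S\xi)^2-\sum_{i,j}\la D_{e_i}\xi,e_j\ra\la D_{e_j}\xi,e_i\ra\Bigr)\,dV(x,S)\geq0,
\end{equation}
where $e_1,e_2$ is an orthonormal basis of the plane $S$.
\end{definition}

Inequality \eqref{eq-second} passes to varifold limits. So, by Allard's compactness theorem \cite{All}, a sequence of stable integral varifolds with locally bounded mass subconverges to a stable integral varifold.

\begin{lemma}\label{lem-cones}
Let $C$ be a nonzero stationary integral $2$-cone in $\R^N$ with $\theta_C(0)<2$. Then $C$ has multiplicity one, and its link is a great circle or a finite connected net of geodesic arcs meeting in threes at $120^\circ$. If $N=3$, then $C$ is of type $\PP$, $\YY$ or $\TT$.
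\end{lemma}

\begin{proof}
By \cite{AA} the link is a finite geodesic net with integer multiplicities. If $m$ arcs, counted with multiplicity, issue from a point of the link, the density of $C$ there is $m/2$. This is at most $\theta_C(0)$, so $m\leq3$. Each component of the link contributes at least $1$ to $\theta_C(0)$. The first assertion follows.

In $\mathbb S^2$ there are exactly ten such nets \cite{H,T}. The seven which are not the links of $\PP,\YY,\TT$ have either no triangular face or two, and their other faces have four or five sides. A triangular face has area $\pi$ and perimeter $3\ell$. Any other face has area $a\leq2\pi/3$, so its perimeter is at least $\sqrt{a(4\pi-a)}\geq\sqrt5\,a$ by the isoperimetric inequality. Hence these seven nets have length at least $\min\{2\sqrt5\,\pi,\ 3\ell+\sqrt5\,\pi\}>4\pi$, and their cones have density greater than $2$.
\end{proof}

The next statement collects the regularity theory that we need. Item (i) follows from the $\epsilon$-regularity theorems of Allard \cite{All} near $\PP$ and of Simon \cite{S2} near $\YY$ (see also \cite{CES}). In item (ii), smoothness up to the junction is due to Kinderlehrer, Nirenberg and Spruck \cite{KNS}, and smooth convergence is the static case of the main theorem of \cite{SW}.

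\begin{theorem}\label{thm-reg}
\begin{enumerate}[(i)]
\item Let $V_k$ be stationary integral $2$-varifolds in $\R^N$ converging to a cone $C$ as in Lemma \ref{lem-cones}, and let $\cA=\cA(a,b)$ with $0<a<b$. For large $k$, $V_k$ has multiplicity one in $\cA$, and there is a homeomorphism $\Phi_k:C\cap\cA\to\spt V_k\cap\cA$ which preserves $|x|$. The maps $\Phi_k$ are $C^1$ on each closed face of $C\cap\cA$ and converge there to the identity in $C^1$.
\item Suppose $N=3$. Near a point where a tangent cone is of type $\PP$ or $\YY$, a stationary integral $2$-varifold is the image of that cone by a smooth diffeomorphism. Moreover, the maps $\Phi_k$ in (i) can be chosen to be smooth diffeomorphisms of $\cA$ which preserve $|x|$ and converge smoothly to the identity.
\end{enumerate}
\end{theorem}

\subsection{Minimal surfaces with triple junctions}

\begin{definition}
A {\it triple junction surface} is a closed set $E\subset\R^3$ which is locally the image of $\PP$ or $\YY$ by a smooth diffeomorphism, and whose sheets are minimal and meet at $120^\circ$. We call $E$ stable if the associated multiplicity one varifold is stable.
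\end{definition}

The singular set $\Gamma$ of such an $E$ is a properly embedded one-dimensional manifold. Cutting $E$ along $\Gamma$ gives a smooth surface $\si$, possibly disconnected and non-orientable, whose boundary covers $\Gamma$ three times. For a local unit normal $\nu$ we set $A(u,v)=\la D_uv,\nu\ra$, and we use the same letter for the shape operator. The Gauss curvature $K$ satisfies $A^2=\frac12|A|^2I=-KI$.

Near a point of $\Gamma$, let $\tau$ be a unit tangent of $\Gamma$ and let a prime denote the derivative along $\tau$. An index $j\in\{1,2,3\}$ will indicate the value of a quantity on the $j$-th sheet. Let $\eta_j$ be the outward conormals, and choose the normals $\nu_j=\tau\times\eta_j$. Then
$$\sum_j\eta_j=\sum_j\nu_j=0.$$
We put
$$\kappa_j=\la\tau',\eta_j\ra,\qquad \mu_j=\la\tau',\nu_j\ra=-A(\eta_j,\eta_j),\qquad \sigma=\la\eta_j',\nu_j\ra=A(\tau,\eta_j).$$
The function $\sigma$ does not depend on $j$, because the angles between the sheets are constant. The function $\kappa$ is globally defined on $\p\si$.

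\begin{definition}
An {\it admissible function} is a smooth function $\phi$ of a point of $\si$ and a unit normal at that point, which changes sign with the normal and satisfies $\phi_1+\phi_2+\phi_3=0$ along $\Gamma$. If $\phi,\tilde\phi$ are admissible and one of them has compact support, we set
$$Q(\phi,\tilde\phi)=\int_\si\bigl(\la\nabla\phi,\nabla\tilde\phi\ra-|A|^2\phi\tilde\phi\bigr)-\int_{\p\si}\kappa\,\phi\tilde\phi .$$
\end{definition}

The integrands do not depend on the choice of normal. The form $Q$ is the usual index form of a triple junction surface (see \cite{HMRR,W}). We derive it from Definition \ref{def-stable} in order to fix the signs.

\begin{lemma}\label{lem-index}
If $E$ is stable, then $Q(\phi,\phi)\geq0$ for every admissible $\phi$ with compact support.
\end{lemma}

\begin{proof}
Along $\Gamma$ put $\xi=\frac23\sum_j\phi_j\nu_j$. Then $\xi=z_j\eta_j+\phi_j\nu_j$ for each $j$, with suitable functions $z_j$. Extend $z\eta$ to a compactly supported tangent field $W$ on $\si$, and let $\xi=W+\phi\nu$. This field is continuous on $E$ and smooth on $\si$.

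We can use $\xi$ in \eqref{eq-second}. Indeed, let $P$ be the nearest point projection to $\Gamma$. Replace $\xi$ by $\xi\circ P$ within distance $\epsilon$ of $\Gamma$, and interpolate up to distance $2\epsilon$. The new fields extend to elements of $C_c^\infty(\R^3;\R^3)$, and they converge to $\xi$ in $H^1(\si)$ as $\epsilon\to0$.

We have $D_u\xi=\nabla_uW-\phi Au+\la\nabla\phi+AW,u\ra\nu$. By the Codazzi equation $\diver A=0$, and by the Ricci identity
$$\diver(W\diver W-\nabla_WW)=(\diver W)^2-\mathrm{tr}\bigl((\nabla W)^2\bigr)+|AW|^2 .$$
So the integrand of \eqref{eq-second} equals
$$|\nabla\phi|^2-|A|^2\phi^2+\diver\bigl(2\phi AW+W\diver W-\nabla_WW\bigr).$$
The last term gives the integral over $\Gamma$ of $-\sum_j(2\phi_jz_j\mu_j+z_j^2\kappa_j)$. When we pass from one sheet to the next, the complex numbers $z_j+i\phi_j$ and $\kappa_j+i\mu_j$ are multiplied by the same primitive cube root of unity. Hence $\sum_j(z_j+i\phi_j)^2(\kappa_j-i\mu_j)=0$. The real part of this identity says that $\sum_j(2\phi_jz_j\mu_j+z_j^2\kappa_j)=\sum_j\kappa_j\phi_j^2$. Thus the left side of \eqref{eq-second} is $Q(\phi,\phi)$.
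\end{proof}

\begin{lemma}\label{lem-rot}
The coordinates $\psi^1,\psi^2,\psi^3$ of $\psi=x\times\nu$ are admissible, and $Q(\phi,\psi^b)=0$ for every admissible $\phi$ with compact support.
\end{lemma}

\begin{proof}
Admissibility follows from $\sum_j\nu_j=0$. Fix $e\in\R^3$ and let $u=\la\psi,e\ra=\la F,\nu\ra$, where $F=e\times x$. Since $F$ is a Killing field, $\Delta u+|A|^2u=0$. Along $\Gamma$,
\begin{align*}
\p_{\eta_j}u_j-\kappa_ju_j&=\la e,\tau\ra-\sigma\la F,\tau\ra+\mu_j\la F,\eta_j\ra-\kappa_j\la F,\nu_j\ra\\
&=\la e,\tau\ra-\sigma\la F,\tau\ra+\la F\times\tau',\tau\ra ,
\end{align*}
which does not depend on $j$. Now integrate by parts and use $\sum_j\phi_j=0$.
\end{proof}

\subsection{Harmonic forms and their coordinates}

\begin{definition}
A {\it harmonic form} on a triple junction surface is a smooth, closed and coclosed one-form $\omega$ on $\si$ such that, along $\Gamma$,
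\begin{equation}\label{eq-kirch}
\omega_1(\tau)=\omega_2(\tau)=\omega_3(\tau),\qquad \sum_j\omega_j(\eta_j)=0 .
\end{equation}
Its {\it conjugate field} is $X=\nu\times\omega^\sharp$, where $\omega^\sharp$ is the tangent field dual to $\omega$.
\end{definition}

\begin{lemma}\label{lem-test}
The coordinates $X^1,X^2,X^3$ of the conjugate field of a harmonic form are admissible, and for every $\zeta\in C_c^\infty(\R^3)$
\begin{equation}\label{eq-test}
\sum_{a=1}^3Q(\zeta X^a,\zeta X^a)=\int_\si|\nabla\zeta|^2|\omega|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $Z=\omega^\sharp$. By \eqref{eq-kirch}, along $\Gamma$ we can write $Z_j=p\,\tau+q_j\eta_j$ with $\sum_jq_j=0$. Then $X_j=p\,\eta_j-q_j\tau$, so $\sum_jX_j=0$. This gives admissibility.

The Bochner formula yields
$$\sum_a|\nabla X^a|^2-|A|^2|X|^2=|\nabla Z|^2+|AX|^2-|A|^2|Z|^2=|\nabla Z|^2+K|Z|^2=\tfrac12\Delta|Z|^2 .$$
After an integration by parts we get
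\begin{equation}\label{eq-parts}
\sum_aQ(\zeta X^a,\zeta X^a)=\int_\si|\nabla\zeta|^2|Z|^2+\int_{\p\si}\zeta^2\bigl(\la\nabla_\eta Z,Z\ra-\kappa|Z|^2\bigr).
\end{equation}
On the $j$-th sheet, $\nabla_\tau Z=(p'-\kappa_jq_j)\tau+(q_j'+\kappa_jp)\eta_j$. The tensor $\nabla Z$ is symmetric and trace-free, so $\nabla_{\eta_j}Z=(q_j'+\kappa_jp)\tau-(p'-\kappa_jq_j)\eta_j$. Therefore
$$\la\nabla_{\eta_j}Z,Z_j\ra-\kappa_j|Z_j|^2=p\,q_j'-p'q_j .$$
The sum over $j$ vanishes, and so does the boundary integral in \eqref{eq-parts}.
\end{proof}

\begin{proposition}\label{prop-flux}
Let $E$ be a stable triple junction surface, and let $\omega$ be a harmonic form with $\int_{\si\cap B_R}|\omega|^2=o(R^2)$ as $R\to\infty$. Then for every $\zeta\in C_c^\infty(\R^3)$
\begin{equation}\label{eq-flux}
\int_\si\bigl(D_{\nabla\zeta}X\times\psi-X\times D_{\nabla\zeta}\psi\bigr)=0 .
\end{equation}
\end{proposition}

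\begin{proof}
Take $\zeta_R\in C_c^\infty(B_{2R})$ equal to $1$ on $B_R$, with $|D\zeta_R|\leq2/R$. Let $\phi$ be admissible with support in $B_R$. By Lemma \ref{lem-index} the Cauchy--Schwarz inequality holds for $Q$, and each term on the left of \eqref{eq-test} is nonnegative. Hence
$$Q(X^a,\phi)^2=Q(\zeta_RX^a,\phi)^2\leq Q(\phi,\phi)\,\frac4{R^2}\int_{\si\cap B_{2R}}|\omega|^2 .$$
Letting $R\to\infty$ we obtain $Q(X^a,\phi)=0$. Together with Lemma \ref{lem-rot}, this gives
$$0=Q(X^a,\zeta\psi^b)-Q(\zeta X^a,\psi^b)=\int_\si\la\nabla\zeta,\ \psi^b\nabla X^a-X^a\nabla\psi^b\ra .$$
The part of this identity which is skew-symmetric in $(a,b)$ is \eqref{eq-flux}.
\end{proof}

\section{The four-piece property and other results}

Let $V$ be a stationary integral $2$-varifold in $\R^3$ with $\theta_V(\infty)=\theta_\TT$, and let $E=\spt V$. By Lemma \ref{lem-cones}, all tangent cones of $V$ at infinity are of type $\TT$. We will not need to know that they coincide. By Theorem \ref{thm-reg} and compactness, for every $R$ larger than some $R_0$ there are a rotated copy $\TT_R$ of $\TT$ and a diffeomorphism $\Phi_R$ of $\cA=\cA(1,2)$, preserving $|x|$, such that
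\begin{equation}\label{eq-shell}
\Phi_R(\TT_R\cap\cA)=R^{-1}E\cap\cA,\qquad \lim_{R\to\infty}\|\Phi_R-\mathrm{id}\|_{C^2}=0 .
\end{equation}
We increase $R_0$ so that the maps $\Phi_R$, $R\geq R_0$, are defined and uniformly bi-Lipschitz, and we put $r_j=2^jR_0$.

It follows that $\{|x|\geq R_0\}\setminus E$ has four components $U_1,\dots,U_4$, which we call the {\it chambers} of $V$. Each chamber meets each sphere $\p B_R$, $R\geq R_0$, in a curvilinear triangle. The singular set of $E\setminus B_{R_0}$ consists of four proper arcs $\Gamma_1,\dots,\Gamma_4$, where $\Gamma_a$ is adjacent to the three chambers different from $U_a$.

\begin{theorem}[The four-piece property]\label{thm-four}
Let $V$ be a stable integral $2$-varifold in $\R^3$ with $\theta_V(\infty)=\theta_\TT$. Then the chambers of $V$ lie in four different components of $\R^3\setminus\spt V$.
\end{theorem}

\begin{proof}
If $V$ has a point of density $\theta_\TT$, then it is a cone of type $\TT$ by \eqref{eq-cone}, and the conclusion holds. Otherwise, by Lemma \ref{lem-cones} and Theorem \ref{thm-reg}, $E=\spt V$ is a stable triple junction surface. Suppose that $U_4$ and another chamber lie in the same component of $\R^3\setminus E$. For $R\geq R_0$ let $c_R\subset E$ be the oriented boundary of the triangle $U_4\cap\p B_R$. Below, $c$ and $C$ denote positive constants which may depend on $E$.

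\begin{claim}\label{claim-link}
There is a smooth closed one-form $\omega^0$, defined in a neighborhood of $E$ in $\R^3$, such that $|\omega^0|\leq C(1+|x|)^{-1}$ on $E$ and $\int_{c_R}\omega^0=1$ for all $R\geq R_0$.
\end{claim}

The components of $\R^3\setminus\TT$ are convex cones. In each shell $\cA(r_j,r_{j+1})$ take the images by $r_j\Phi_{r_j}$ of the axes of the components of $\R^3\setminus\TT_{r_j}$, and join consecutive ones by arcs in the spheres $\p B_{r_j}$. Since the maps $\Phi_R$ are uniformly bi-Lipschitz, we obtain in each chamber a proper ray whose $j$-th portion has length at most $Cr_j$ and distance at least $cr_j$ from $E$. By assumption, we can join the ray in $U_4$ to one of the other rays by a compact arc in $\R^3\setminus E$. The result is a proper piecewise smooth curve $\gamma:\R\to\R^3\setminus E$ such that
$$\dist(y,E)\geq c(1+|y|)\ \text{ for } y\in\gamma,\qquad \mathrm{length}(\gamma\cap B_r)\leq C(1+r).$$
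Let $\omega^0$ be the one-form dual to the Biot--Savart field
$$\frac1{4\pi}\int_\R\frac{\gamma'(s)\times(x-\gamma(s))}{|x-\gamma(s)|^3}\,ds .$$
For $x\in E$ and $y\in\gamma$ we have $|x-y|\geq c(1+|x|+|y|)$, which gives the bound for $|\omega^0|$.

Cut $\gamma$ at $\p B_S$ and close it by a great circle arc of that sphere. As $S\to\infty$, the forms of these closed curves converge to $\omega^0$ smoothly on compact subsets of $\R^3\setminus\gamma$. By Amp\`ere's law, $\omega^0$ is therefore closed, and $\int_{c_R}\omega^0$ is the intersection number of $\gamma$ with $U_4\cap\p B_R$. For large generic $R$ this number is $1$, if we orient $\gamma$ suitably. The loops $c_R$ are homotopic in $E$, so the claim follows.

\begin{claim}\label{claim-harm}
There is a harmonic form $\omega$ on $E$ such that
\begin{equation}\label{eq-growth}
\int_{c_R}\omega=1\ \text{ for } R\geq R_0,\qquad \int_{\si\cap B_{r_j}}|\omega|^2\leq C(j+1)\ \text{ for } j\geq0 .
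\end{equation}
\end{claim}

Let $H_m$ be the space of functions in $H^1(\si\cap B_{r_m})$ whose three traces on $\Gamma$ agree. The surface $\si\cap\overline{B_{r_m}}$ is compact with Lipschitz boundary, so $dH_m$ is closed in $L^2$. Let $\omega^m=\omega^0+df_m$, for $m\geq1$, minimize the $L^2$ norm among all $f_m\in H_m$. No condition is imposed on $\p B_{r_m}$. Then
\begin{equation}\label{eq-weak}
\int_{\si\cap B_{r_m}}\la\omega^m,dg\ra=0\qquad\text{for all } g\in H_m .
\end{equation}
Fix $m$ and put $e_j=\int_{\si\cap B_{r_j}}|\omega^m|^2$ for $j\leq m$. By Claim \ref{claim-link}, the integrals of $|\omega^0|^2$ over the sets $E^j=E\cap\cA(r_j,r_{j+1})$ are uniformly bounded. Hence $e_m\leq C(m+1)$.

Let $j<m$ and let $\bar f$ be the mean value of $f_m$ on $E^j$. Since $\TT\cap\cA$ is connected, \eqref{eq-shell} gives the Poincar\'e inequality
$$\int_{E^j}(f_m-\bar f)^2\leq Cr_j^2\int_{E^j}|\omega^m-\omega^0|^2\leq Cr_j^2\,(e_{j+1}-e_j+1).$$
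Take $g=\chi(f_m-\bar f)$ in \eqref{eq-weak}, where $0\leq\chi\leq1$, $\chi=1$ on $B_{r_j}$, $\chi=0$ outside $B_{r_{j+1}}$, and $|D\chi|\leq2/r_j$. We find
$$\int\chi|\omega^m|^2=\int\chi\la\omega^m,\omega^0\ra-\int_{E^j}(f_m-\bar f)\la\omega^m,d\chi\ra ,$$
and so $e_j\leq C(j+1)+C(e_{j+1}-e_j)$, with $C$ independent of $j$ and $m$. Thus $e_j\leq\vartheta e_{j+1}+j+1$, where $\vartheta=C/(C+1)<1$. By iteration,
$$e_j\leq\vartheta^{m-j}e_m+\sum_{l\geq0}\vartheta^l(j+l+1)\leq C'(j+1),$$
with $C'$ independent of $j$ and $m$.

A subsequence of $\omega^m$ now converges weakly in $L^2_{loc}$ to a form $\omega$ which satisfies the bound in \eqref{eq-growth}. On each ball $B_{r_m}$ we have $\omega-\omega^0\in dH_m$, and $\int\la\omega,dg\ra=0$ for all $g\in H_m$ with compact support in $B_{r_m}$. So locally $\omega=dh$, where $h$ has equal traces on $\Gamma$ and is a critical point of the Dirichlet energy among such functions.

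The function $h$ is smooth up to $\p\si$. Indeed, choose coordinates $(s,y)$, $y\geq0$, on the three sheets, with $s$ a common parameter along $\Gamma$. Translations in $s$ preserve the condition on the traces. Difference quotients then show that all derivatives $\p_s^kh$ are locally in $H^1$, and the equation $\Delta h=0$ controls the remaining derivatives. Integration by parts gives the second condition in \eqref{eq-kirch}, so $\omega$ is a harmonic form. Finally, on each ball $\omega-\omega^0$ is the differential of a function which is continuous on $E$ and smooth on $\si$. Hence $\omega$ and $\omega^0$ have the same periods, and the claim is proved.

\medskip

By \eqref{eq-growth}, there is a subsequence $R_k$ of the radii $r_j$ for which the integrals of $|\omega|^2$ over $\cA(R_k,2R_k)$ are bounded. Let $\tilde\omega_k$ be the pull-back of $\omega$ to $E_k=R_k^{-1}E$ by the dilation, and let $\tilde X_k$ be its conjugate field. The $L^2$ norm of a one-form on a surface is scale invariant, so the $\tilde X_k$ are bounded in $L^2(E_k\cap\cA)$.

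After passing to a subsequence and composing with rotations, we have diffeomorphisms $\Phi_k$ of $\cA$ which preserve $|x|$, map $\TT\cap\cA$ onto $E_k\cap\cA$, and converge to the identity in $C^2$. We label the vertices so that $U_4$ corresponds to the convex cone spanned by $v_1,v_2,v_3$. On the face $F_{ij}$ of $\TT$ spanned by $v_i$ and $v_j$ we use the normal
$$\nu_{ij}=\frac{v_i\times v_j}{\sin\ell}$$
and polar coordinates $(r,t)$, where $t\in[0,\ell]$ increases from $v_i$ to $v_j$. Here $ij$ ranges over $12,23,31,14,24,34$. On $\Phi_k(F_{ij}\cap\cA)$ we use the normal which is close to $\nu_{ij}$. Let $\cA'=\cA(5/4,7/4)$.

\begin{claim}\label{claim-bound}
The maps $\tilde X_k\circ\Phi_k$ are bounded in $H^1(F_{ij}\cap\cA')$.
\end{claim}

Take $\chi\in C_c^\infty(\mathrm{int}\,\cA)$ equal to $1$ on $\cA'$. On $E_k$, identity \eqref{eq-test} reads
$$\int|D(\chi\tilde X_k)|^2=\int\bigl(|\nabla\chi|^2+\chi^2|A|^2\bigr)|\tilde X_k|^2+\int_{\p}\kappa\,|\chi\tilde X_k|^2 .$$
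Both $A$ and $\kappa$ tend to zero uniformly on $E_k\cap\cA$, and the trace inequality holds on the faces with a uniform constant. So the last term can be absorbed, which proves the claim.

\medskip

We may therefore assume that $\tilde X_k\circ\Phi_k$ converges on each $F_{ij}\cap\cA'$, weakly in $H^1$ and strongly in $L^2$. The limit is $X=\nu_{ij}\times\omega_\infty^\sharp$, where $\omega_\infty$ is the $L^2$ limit of $\Phi_k^*\tilde\omega_k$. Put $w=\omega_\infty(\p_t)$ and
$$\Pi(r)=\sum_{ij}\nu_{ij}\int_0^\ell w|_{F_{ij}}(r,t)\,dt,\qquad \tfrac54<r<\tfrac74 .$$
This is an $H^1$ function with values in $\R^3$. We have $\la\nu_{i4},v_4\ra=0$. Since $v_4=-v_1-v_2-v_3$, we also have
$$\la\nu_{12},v_4\ra=\la\nu_{23},v_4\ra=\la\nu_{31},v_4\ra=-\frac{\det(v_1,v_2,v_3)}{\sin\ell}=:\lambda\neq0 .$$
By \eqref{eq-growth}, for every $r$ the integral of $\Phi_k^*\tilde\omega_k$ around the spherical triangle with vertices $rv_1,rv_2,rv_3$ is $\pm1$. The sign does not depend on $k$ or $r$. Passing to the limit,
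\begin{equation}\label{eq-period}
\la\Pi(r),v_4\ra\equiv\pm\lambda .
\end{equation}

Now let $\zeta=\zeta(|x|)$ be smooth, equal to $1$ on $B_{5/4}$ and to $0$ outside $B_{7/4}$. By \eqref{eq-growth}, Proposition \ref{prop-flux} applies to $E_k$ and $\tilde\omega_k$. The integrand of \eqref{eq-flux} is supported in $\cA'$. It is linear in $\tilde X_k$ and its first derivatives, with uniformly convergent coefficients. So \eqref{eq-flux} passes to the limit, and
$$\sum_{ij}\int_{F_{ij}}\zeta'(r)\,\bigl(\p_rX\times\psi-X\times\p_r\psi\bigr)\,r\,dr\,dt=0 .$$
On $F_{ij}$ we have $\psi=x\times\nu_{ij}=-\p_t$ and $\p_r\psi=\psi/r$. Moreover $X\times\psi=-\la X,x\ra\nu_{ij}=w\,\nu_{ij}$. Hence the expression in parentheses is $(\p_rw-2w/r)\nu_{ij}$, and
$$\int_{5/4}^{7/4}\zeta'(r)\bigl(r\Pi'(r)-2\Pi(r)\bigr)\,dr=0 .$$
Take the scalar product with $v_4$. By \eqref{eq-period} and $\int\zeta'\,dr=-1$ we get $2\lambda=0$, which is a contradiction.
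\end{proof}

We next reduce the codimension. The reason behind the following statement is that the coordinate functions span the first eigenspace of the link of $\TT$. The counting argument is a standard one for harmonic functions of polynomial growth, see \cite{CM,Li}. It does not use stability.

\begin{proposition}\label{prop-codim}
Let $V$ be a stationary integral $2$-varifold in $\R^N$ which has a tangent cone at infinity of type $\TT$. Then $\spt V$ lies in a three-dimensional affine subspace.
\end{proposition}

\begin{proof}
We first check that all tangent cones at infinity are of type $\TT$. They form a compact connected set, in which the cones of type $\TT$ are a closed subset. By Lemma \ref{lem-cones} and Theorem \ref{thm-reg}(i), the link of a tangent cone close to one of type $\TT$ is a geodesic net with four vertices, joined in pairs by arcs of length close to $\ell$. The balancing condition at one vertex is a nontrivial linear relation among the four vertices. So this cone lies in a three-dimensional subspace, and it is of type $\TT$ by Lemma \ref{lem-cones}. Thus the subset is also open.

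Let $\alpha_1^2\leq\alpha_2^2\leq\cdots$, with $\alpha_j\geq0$, be the eigenvalues of $-d^2/dt^2$ on the link of $\TT$, for continuous functions whose outgoing derivatives add up to zero at each vertex. Let $\varphi_j$ be corresponding orthonormal eigenfunctions. An eigenfunction $\varphi$ with $0<\alpha<\pi/\ell$ is determined by its values at the vertices, and these satisfy
$$\sum_{j\neq i}\varphi(v_j)=3\cos(\alpha\ell)\,\varphi(v_i),\qquad i=1,\dots,4 .$$
The matrix on the left has eigenvalues $3,-1,-1,-1$. Therefore
\begin{equation}\label{eq-spec}
\alpha_1=0,\qquad \alpha_2=\alpha_3=\alpha_4=1,\qquad \alpha_5\geq\pi/\ell>1 .
\end{equation}

Suppose the proposition fails. Then there is a five-dimensional space $\mathcal L$ of affine functions, containing the constants, on which
$$I_R(f,g)=R^{-2}\int_{B_R}fg\,d\|V\|$$
is positive definite for large $R$. Let $G(R)$ be the Gram determinant of $I_R$ in a fixed basis which contains the function $1$. Hadamard's inequality gives $G(R)\leq CR^8$. We will show that
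\begin{equation}\label{eq-gram}
\limsup_{R\to\infty}\frac{G(R)}{G(2R)}\leq4^{-(\alpha_1+\dots+\alpha_5)} .
\end{equation}
By \eqref{eq-spec} the right side is less than $2^{-8}$, so this contradicts the bound for $G$.

Let $R_k\to\infty$. Choose a basis $f_{k,1},\dots,f_{k,5}$ of $\mathcal L$ which is orthonormal for $I_{2R_k}$ and in which $I_{R_k}$ is diagonal, with entries $4\geq\beta_{k,1}\geq\dots\geq\beta_{k,5}$. Then $G(R_k)/G(2R_k)=\prod_j\beta_{k,j}$. Along a subsequence, $\beta_{k,j}\to\beta_j$, and the rescalings of $V$ by $R_k^{-1}$ converge to a cone which we identify with $\TT$.

The functions $f_{k,j}(R_kx)$ are weakly harmonic on the rescaled varifolds. By the mean value and Caccioppoli inequalities, they have uniformly bounded supremum and energy there on compact subsets of $B_2$. By Theorem \ref{thm-reg}(i) they subconverge to locally bounded functions $g_j$ on $\TT\cap B_2$ which are weakly harmonic away from the origin. Let $I_R$ now denote the same form on $\TT$. For $g=\sum a_jg_j$ we get
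$$I_1(g,g)=\sum\beta_ja_j^2,\qquad I_2(g,g)\leq\sum a_j^2 .$$
Since $g$ is bounded near the origin, separation of variables gives $g=\sum_mb_mr^{\alpha_m}\varphi_m$. Given $j\leq5$, choose a unit vector $(a_1,\dots,a_j,0,\dots,0)$ for which $b_1=\dots=b_{j-1}=0$. Then
$$\beta_j\leq I_1(g,g)\leq4^{-\alpha_j}I_2(g,g)\leq4^{-\alpha_j},$$
and \eqref{eq-gram} follows.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem B]
(i) By Proposition \ref{prop-codim} we may assume $N=3$. By \eqref{eq-cone} it suffices to find a point of density $\theta_\TT$. If there is none, then $E=\spt V$ is a triple junction surface. For $p\in\Gamma$, let $\mathcal U(p)$ be the set of components of $\R^3\setminus E$ whose closure contains $p$. This set is locally constant along $\Gamma$. The component of $\Gamma$ which contains $\Gamma_1$ is a properly embedded line, so its other end is $\Gamma_a$ for some $a\neq1$. The component of $\R^3\setminus E$ which contains $U_1$ belongs to $\mathcal U(p)$ for $p\in\Gamma_a$. By Theorem \ref{thm-four}, it does not belong to $\mathcal U(p)$ for $p\in\Gamma_1$. This is a contradiction.

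(ii) By Lemma \ref{lem-cones}, a tangent cone at infinity is of type $\PP$, $\YY$ or $\TT$. In the last case we apply (i). In the first two cases Theorem \ref{thm-reg}(i) gives a point of $V$ with density $1$ or $3/2$, respectively, and we conclude by \eqref{eq-cone}.
\end{proof}

\begin{proof}[Proof of Theorem A]
An Almgren minimal set $E$ is rectifiable \cite{Alm}. Comparing $E$ with its images by the maps $x\mapsto x+t\xi(x)$, we see that the associated multiplicity one varifold is stable. By \cite{D}, $E$ has finite density at infinity, and this is the density of its blow-down limits, which are Almgren minimal cones. By \cite{T} these cones are of type $\PP$, $\YY$ or $\TT$. So the density at infinity is at most $\theta_\TT<2$, and Theorem B(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem C]
Write $\theta_k=\theta_{V_k}$ and fix $0<\rho\leq1/4$. All area ratios of $\TT$ are at most $\theta_\TT$, so
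\begin{equation}\label{eq-ratio}
\limsup_{k\to\infty}\ \sup_{|p|\leq\rho}\theta_k(p,1/2)\leq\theta_\TT .
\end{equation}
By Lemma \ref{lem-cones}, for large $k$ all tangent cones of $V_k$ in $\overline{B_\rho}$ are of type $\PP$, $\YY$ or $\TT$. Since $\rho$ is arbitrary, it is enough to show that the last type occurs for all large $k$. Suppose that, along a subsequence, it does not. Note that $3/2<7/4<\theta_\TT$, and define
$$s_k=\inf\{r\in(0,1/2];\ \theta_k(p,r)\geq7/4\ \text{ for some } p\in\overline{B_\rho}\}.$$
Since $\theta_k(0,r)\to\theta_\TT$ for each fixed $r$, we have $s_k\to0$. Also $s_k>0$, because otherwise monotonicity and upper semicontinuity would give a point of $\overline{B_\rho}$ with density at least $7/4$.

Choose $q_k\in\overline{B_\rho}$ with $\theta_k(q_k,2s_k)\geq7/4$. By monotonicity, $\TT$ has density at least $7/4$ at every limit point of $q_k$, so $q_k\to0$. By \eqref{eq-ratio}, the images of $V_k$ under $x\mapsto(x-q_k)/s_k$ subconverge to a stable integral varifold $V$ in $\R^3$ with $7/4\leq\theta_V(\infty)\leq\theta_\TT$. By Theorem B, $V$ is a cone of type $\TT$ with some vertex $q$. Then $\theta_k(q_k+s_kq,\,s_k/2)\to\theta_\TT$ and $q_k+s_kq\to0$. For large $k$ this contradicts the definition of $s_k$.
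\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W. K. Allard, {\it On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem{AA} W. K. Allard and F. J. Almgren, {\it The structure of stationary one dimensional varifolds with positive density}, Invent. Math. 34 (1976).

\bibitem{Alm} F. J. Almgren, {\it Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints}, Mem. Amer. Math. Soc. 165 (1976).

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, {\it Harmonic functions with polynomial growth}, J. Differential Geom. 46 (1997).

\bibitem{CES} M. Colombo, N. Edelen and L. Spolaor, {\it The singular set of minimal surfaces near polyhedral cones}, J. Differential Geom. 120 (2022).

\bibitem{D} G. David, {\it H\"older regularity of two-dimensional almost-minimal sets in $\R^n$}, Ann. Fac. Sci. Toulouse Math. 18 (2009).

\bibitem{H} A. Heppes, {\it Isogonale sph\"arische Netze}, Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math. 7 (1964).

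\bibitem{HMRR} M. Hutchings, F. Morgan, M. Ritor\'e and A. Ros, {\it Proof of the double bubble conjecture}, Ann. of Math. 155 (2002).

\bibitem{KNS} D. Kinderlehrer, L. Nirenberg and J. Spruck, {\it Regularity in elliptic free boundary problems I}, J. Analyse Math. 34 (1978).

\bibitem{Li} P. Li, {\it Harmonic sections of polynomial growth}, Math. Res. Lett. 4 (1997).

\bibitem{Lia} X. Liang, {\it Global regularity for minimal sets near a $\TT$-set and counterexamples}, Rev. Mat. Iberoam. 30 (2014).

\bibitem{LM1} V. Lima and A. Menezes, {\it A two-piece property for free boundary minimal surfaces in the ball}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem{LM2} V. Lima and A. Menezes, {\it A two-piece property for free boundary minimal hypersurfaces in the $(n+1)$-dimensional ball}, arXiv:2110.01139.

\bibitem{NZ} K. Naff and J. J. Zhu, {\it Half-space intersection properties for minimal hypersurfaces}, arXiv:2401.09669.

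\bibitem{PZ} D. Parise and J. J. Zhu, {\it Uniqueness of free boundary minimal annuli}, arXiv:2609.17512.

\bibitem{R1} A. Ros, {\it A two-piece property for compact minimal surfaces in a three-sphere}, Indiana Univ. Math. J. 44 (1995).

\bibitem{R2} A. Ros, {\it One-sided complete stable minimal surfaces}, J. Differential Geom. 74 (2006).

\bibitem{SW} F. Schulze and B. White, {\it A local regularity theorem for mean curvature flow with triple edges}, J. Reine Angew. Math. 758 (2020).

\bibitem{S1} L. Simon, {\it Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, Canberra, 1983.

\bibitem{S2} L. Simon, {\it Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).

\bibitem{T} J. E. Taylor, {\it The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces}, Ann. of Math. 103 (1976).

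\bibitem{W} G. Wang, {\it Generalized Bernstein theorem for stable minimal Plateau surfaces}, preprint, 2022.

\end{thebibliography}

\end{document}
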